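\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ph}{\boldsymbol{\phi}}
\newcommand{\dif}{\mathsf{d}}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\dom}{\mathcal{D}}

\begin{document}

\title[Rays of cubic differentials and convex $\RP$-surfaces]{Rays of cubic differentials and boundaries of convex $\RP$-surfaces}
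\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the line segments and corners on the boundary of a properly convex domain in $\RP$ from the flat geometry of its Pick differential, with no assumption on the differential. Interior points of segments correspond bijectively, and isometrically up to a factor $\sqrt6$, to the negative rays satisfying $\int^\infty e^{-\sqrt6\rho(t)}\dif t<\infty$, where $\rho(t)$ is the size of the largest flat square around the ray at time $t$. Corners correspond to parallel families of positive rays with the same property. This extends to arbitrary cubic differentials the description of (piecewise) geodesic boundaries obtained at poles by Loftin, Dumas--Wolf and Nie, and removes the angle restriction from Nie's theorem on third order poles.
\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Convex $\RP$-structures and cubic differentials}
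Let $\Sigma$ be a Riemann surface carrying a holomorphic cubic differential $\ph\not\equiv0$. Wang's equation
\[
\kappa_g=-1+\|\ph\|_g^2
\]
has exactly one complete conformal solution $g$ (see \cite[Theorem 1.1]{nie} and the references there). The pair $(g,\ph)$ consists of the Blaschke metric and the normalized Pick differential of a complete hyperbolic affine sphere. Projectivizing this sphere identifies the universal cover of $\Sigma$ with a properly convex domain $\Omega\subset\RP$, and so gives $\Sigma$ a convex $\RP$-structure $X$. By the work of Cheng and Yau \cite{cy1,cy2}, every properly convex domain arises in this way, except for the ellipse, which corresponds to $\ph=0$.

Since the works of Labourie \cite{labourie} and Loftin \cite{loftin1} on closed surfaces, the shape of $\pa\Omega$ has been read off from $\ph$ in two regimes. Bounded differentials on the disk correspond to Gromov hyperbolic domains \cite{bh2}, which are strictly convex with $C^1$ boundary. In the other regime $\ph$ has a pole of order $m$. This gives a cusp if $m\le2$ \cite{bh1}, a geodesic boundary if $m=3$ \cite{loftin2,loftin3}, and a polygon if $\Sigma=\C$ and $\ph$ is a polynomial \cite{dw}. Nie \cite[Theorems 1.3 and 1.4]{nie} characterized the ends given by poles of every order on an arbitrary surface. For $m\geq3$ he also identified the points of the geodesic sides with negative rays of $\ph$, in a metric preserving way. For $m=3$ his identification requires the rays to make an angle greater than $\arcsin(\sqrt3/4)$ with the geodesic loops around the pole. Related works treat degenerating families of cubic differentials \cite{nie2,ltw,reid} and harmonic maps with certain transcendental Hopf differentials \cite{atw}.

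In this paper we find all the segments and corners of $\pa\Omega$ for \emph{every} pair $(\Sigma,\ph)$. The differential may have essential singularities or infinitely many zeros, its flat metric may be incomplete, and the ends of $\Sigma$ need not be punctures.

\subsection{Edges and negative rays}
We lift $g$ and $\ph$ to $\Omega$. Let $Z$ be the zero set of $\ph$, and give $\Omega\setminus Z$ the flat metric $|\ph|^{2/3}$. We use the following terminology, mostly that of \cite{nie}.
\begin{itemize}
\item A \emph{ray} is a unit speed flat geodesic $\gamma:[0,+\infty)\to\Omega\setminus Z$. It is \emph{negative} if $\ph(\dot\gamma)=-1$ and \emph{positive} if $\ph(\dot\gamma)=1$.
\item A \emph{half-band} (resp.\ \emph{sector}) is an isometrically embedded copy in $\Omega\setminus Z$ of a Euclidean half-strip (resp.\ convex sector).
\item Two rays are \emph{coterminal} if one contains the other. They are \emph{parallel} if they are coterminal to each other or to the two infinite sides of a half-band. Their \emph{distance} is then $0$ or the width of the half-band, respectively.
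\item An \emph{edge} of $\Omega$ is a maximal open line segment $I\subset\pa\Omega$. If $a,b$ are its endpoints, its \emph{Hilbert metric} is $d_I(p,q)=|\log[a,p,q,b]|$. A \emph{corner} is a point of $\pa\Omega$ with more than one supporting line.
\end{itemize}

\begin{definition}[\textbf{Clear rays}]
The \emph{clearance} $\rho(t)\in(0,+\infty]$ of a ray $\gamma$ at time $t$ is the supremum of the $r$ such that the exponential map of $\Omega\setminus Z$ at $\gamma(t)$ is defined on the square $\{|\xi_1|+|\xi_2|<r\}$. Here $(\xi_1,\xi_2)$ are orthonormal coordinates with first axis along $\dot\gamma(t)$. The ray is \emph{clear} if
\[
\int_0^{+\infty}e^{-\sqrt6\,\rho(t)}\,\dif t<+\infty .
\]
\end{definition}
This condition involves neither $g$ nor the projective structure, and it can be checked on $\Sigma$ itself.

Let $\Omega'$ be the union of $\Omega$ and the set of coterminal classes of clear negative rays. Following \cite{nie}, we give it the topology generated by the open subsets of $\Omega$ and the sets $B\cup\pa_\infty B$. Here $B$ is the interior of a half-band whose infinite sides are clear negative rays, and $\pa_\infty B$ is the set of classes of rays contained in $B$. Our main result is:

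\begin{theorem}\label{thm_edges}
For any properly convex domain $\Omega$ and any ray $\gamma$, the following are equivalent:
\begin{enumerate}[(a)]
\item some limit point of $\gamma$ lies in an edge of $\Omega$;
\item $\gamma$ is negative and $\int_0^{+\infty}|\kappa_g(\gamma(t))|\,\dif t<+\infty$;
\item $\gamma$ is negative and clear.
\end{enumerate}
Moreover:
\begin{enumerate}
\item Every clear negative ray converges in $\overline\Omega$. Taking limits gives a bijection from the coterminal classes of such rays to the union of the edges.
\item Two clear negative rays converge to points of the same edge if and only if they are parallel. The Hilbert distance between their limits is then $\sqrt6$ times the distance between the rays.
\item The bijection in (1) extends the identity of $\Omega$ to a homeomorphism from $\Omega'$ to the union of $\Omega$ and its edges.
\end{enumerate}
\end{theorem}

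\subsection{Corners and positive rays}
The corners, and the way they are attached to the edges, have a similar description.

\begin{theorem}\label{thm_corners}
Let $\Omega$ be a properly convex domain.
\begin{enumerate}
\item Every clear positive ray converges to a corner. This gives a bijection from the parallel classes of such rays to the corners of $\Omega$.
\item A corner $p$ is an endpoint of an edge $I$ if and only if there is a sector of angle $\pi/3$ whose sides are a clear negative ray converging to a point of $I$ and a clear positive ray converging to $p$.
\end{enumerate}
\end{theorem}

The two theorems immediately give:
\begin{corollary}
A properly convex domain is strictly convex if and only if it has no clear negative ray. Its boundary is of class $C^1$ if and only if it has no clear positive ray.
\end{corollary}

At a third order pole, a ray tending to the pole has linearly growing clearance, whatever its angle. Let $\Sigma'_\gamma$ be the surface with boundary obtained from $\Sigma$ by adding one point for each coterminal class of rays parallel to $\gamma$, topologized by half-bands \cite[\S5.5]{nie}. We obtain \cite[Theorem 1.4(2)]{nie} without its hypothesis on the angle:

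\begin{corollary}\label{coro_pole}
Let $\gamma$ be any negative ray on $\Sigma$ tending to a third order pole of $\ph$. Then $X$ extends to a convex $\RP$-structure with geodesic boundary on $\Sigma'_\gamma$. The Hilbert metric of the boundary is $\sqrt6$ times the metric given by distances between rays.
\end{corollary}

Edges can also occur where the clearance grows only logarithmically, and the constant $\sqrt6$ then marks an actual threshold (Example \ref{ex_log}).

By Theorem \ref{thm_edges}, all limit points in $\pa\Omega$ of the remaining rays are extreme points. We show that these rays converge whenever $\rho(t)\to+\infty$ (Proposition \ref{prop_conv}). We do not decide whether rays with $\liminf\rho<+\infty$ must converge.

\subsection{Total curvature and asymptotics of the frame}
The equivalence of (b) and (c) is a test of Wiener type. It follows from a two-sided estimate:

\begin{theorem}\label{thm_wiener}
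There is a universal constant $C$ such that, for every ray $\gamma$ in every properly convex domain and every $N>0$,
\[
C^{-1}\int_0^Ne^{-\sqrt6\rho(t)}\dif t-C\ \le\ \int_0^N|\kappa_g(\gamma(t))|\,\dif t\ \le\ C\int_0^Ne^{-\sqrt6\rho(t)}\dif t+C .
\]
\end{theorem}

As in \cite{dw,nie}, we compare Wang's equation with its linearization $\Delta W=6W$. The pointwise bounds in those papers contain a power of the distance to the zeros. No such factor appears here, because we integrate along the ray and measure clearance by squares (see Example \ref{ex_slits}).

To go from (b) to (a), we write a frame $F$ of the affine sphere as $F=Ae^{\Lambda}(\Id+o(1))$, where $A$ is constant and $e^\Lambda$ is the frame of the \c{T}i\c{t}eica affine sphere. The osculation map $Fe^{-\Lambda}$ of \cite{dw,nie} conjugates the error by $e^\Lambda$, so its study needs a specific exponential decay rate. Keeping the error on the right needs only integrability. This step, which is the one behind Corollary \ref{coro_pole}, is close in method to Loftin's asymptotic integration at third order poles \cite{loftin2}.

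The converse is the main new point. Near an edge, the curvature is known to tend to $0$ (see \cite[\S7]{dw}, \cite[Lemma 7.1]{nie}), but these compactness arguments give no rate. We find a bounded function whose derivative along negative geodesics dominates $|\kappa_g|$, up to terms that can be absorbed. This forces the curvature to be integrable.

\subsection*{Organization of the paper}
Chapter \ref{sec_pre} collects background and local estimates. We prove Theorem \ref{thm_wiener} in Chapter \ref{sec_wiener}, Theorem \ref{thm_edges} in Chapter \ref{sec_edges} and Theorem \ref{thm_corners} in Chapter \ref{sec_corners}. Chapter \ref{sec_ex} contains the proof of Corollary \ref{coro_pole} and some examples.

\section{Affine spheres and flat geometry}\label{sec_pre}

\subsection{Background}
Fix a convex cone $\cone\subset\R^3$ over $\Omega$. Let $\iota:\Omega\to\cone$ parametrize the complete affine sphere asymptotic to $\pa\cone$, with $[\iota(q)]=q$. Its image is closed in $\R^3$. Put
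\[
K:=-\kappa_g=1-\|\ph\|_g^2 .
\]
We use the following known facts.
\begin{enumerate}[(A)]
\item The metric $g$ is complete. Either $K>0$ everywhere, or $K\equiv0$. In the second case $\Omega$ is a triangle and $(\Omega,\ph)\cong(\C,\dif z^3)$. See \cite[Theorem 2.11 and Chapter 3]{nie}.
\item The map $\iota$ depends continuously on $\Omega$, for the Hausdorff topology on domains and local $C^\infty$ convergence of maps \cite[Corollary 3.3]{bh1}. The group $\mathrm{SL}(3,\R)$ acts cocompactly on the space of pointed properly convex domains (Benz\'ecri's theorem, see \cite[Theorem 2.7]{bh1}).
\item The conormal map $\iota^*$, defined by $\iota^*(\iota)=1$ and $\iota^*(\dif\iota)=0$, parametrizes a complete affine sphere over the dual domain $\Omega^*$. Its Blaschke metric is $g$ and its normalized Pick differential is $-\ph$. See \cite{loftin_survey} and \cite[\S2.3--2.4]{nie2}.
\end{enumerate}

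Since $\Omega$ is simply connected, a flat geodesic in $\Omega\setminus Z$ is simple, and two such geodesics cannot cross twice. Otherwise there would be a geodesic polygon with at most two vertices, which the Gauss--Bonnet formula excludes because the zeros of $\ph$ have cone angles greater than $2\pi$. In particular, every local isometry from a convex subset of $\C$ to $\Omega\setminus Z$ is injective.

A \emph{flat coordinate} is a local coordinate $z=x+iy$ in which $\ph=-\dif z^3$ or $\ph=-\dif\bar z^3$. With this sign, the negative directions include $\pa_x$. The positive directions are
\[
\nu_1=e^{\pi i/3},\qquad \nu_2=e^{-\pi i/3},\qquad \nu_3=-1 .
\]
Up to translation there are six flat coordinates at each point of $\Omega\setminus Z$, one for each ordering of the positive directions. Writing $g=e^u|\dif z|^2$, we have $u\geq0$ and
\begin{equation}\label{eqn_wang}
\Delta u=2(e^u-e^{-2u}),\qquad K=1-e^{-3u}.
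\end{equation}
The structure equations of the affine sphere \cite[\S3.1]{nie} read
\begin{equation}\label{eqn_structure}
\iota_{zz}=u_z\iota_z-\tfrac1{\sqrt2}e^{-u}\iota_{\bar z},\qquad \iota_{z\bar z}=\tfrac12e^u\iota .
\end{equation}

\subsection{Local estimates}
From now on, norms of $1$-forms and Laplacians refer to the flat metric. We say that $q$ is the \emph{center of a flat disk of radius $R$} if the exponential map of $\Omega\setminus Z$ at $q$ is defined on the open disk of radius $R$.

\begin{lemma}\label{lemma_local}
There is a universal constant $C_0$ such that the following hold on $\Omega\setminus Z$.
\begin{enumerate}
\item $|\dif K|\le C_0K$.
\item If $K(q)e^{C_0R}<1$, then $q$ is the center of a flat disk of radius $R$.
\item If $q$ is the center of a flat disk of radius $R$, then $e^{u(q)}-1\le4/R^2$.
\item The functions $K$ and $w:=e^u-1$ satisfy $\Delta K\le6K$, $\Delta w\ge6w$ and $K\le3w$.
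\end{enumerate}
\end{lemma}
Part (3) is a form of the coarse bound of \cite[\S2.5]{nie}.

\begin{proof}
We first note that a flat geodesic of finite length along which $\sup K<1$ can be extended. Indeed, its $g$-length is finite, so it has an endpoint in $\Omega$, and $K<1$ at that point. Thus (2) follows from (1).

(1) By (B), $\|\nabla\ph\|_g$ has a universal bound. Since $\|\ph\|_g=e^{-3u/2}$, we get
\[
|\dif K|=e^{u/2}\,|\dif K|_g\le Ce^{u/2}\|\ph\|_g\|\nabla\ph\|_g\le C_1
\]
with $C_1$ universal. This proves (1) where $K\geq\frac12$. If $K(q)\le\frac12$, the first observation shows that $q$ is the center of a flat disk of radius $1/(4C_1)$, on which $K\le\frac34$. On this disk $u$ is comparable to $K$, and $\Delta u=cu$ for a function $c\geq0$ with a universal bound. The Harnack inequality and the interior gradient estimate \cite[Theorems 8.20 and 3.9]{gt} give $|\dif u(q)|\le Cu(q)$, and (1) follows.

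(3) We may assume that $u$ is smooth on the closed disk $|z|\le R$. Put
\[
U(z)=\log\frac{(4+R^2)R^2}{(R^2-|z|^2)^2}.
\]
Then $\Delta U=\frac{8}{4+R^2}e^U$ and $e^{-3U}\le e^{-U}\le\frac{R^2}{4+R^2}$. Hence $\Delta U\le2(e^U-e^{-2U})$. As $U$ tends to $+\infty$ at the boundary, the maximum principle gives $u(0)\le U(0)$.

(4) By \eqref{eqn_wang},
\[
\Delta K\le3e^{-3u}\Delta u=6e^{-2u}K,\qquad \Delta w\ge e^u\Delta u=2(e^u+1+e^{-u})w\geq 6w.
\]
Finally, $K\le3u\le3w$.
\end{proof}

\subsection{The frame}
Given a flat coordinate, let $F$ be the matrix with columns
\[
v_j=\tfrac13\big(\iota+\sqrt2\,e^{-u/2}\dif\iota(\nu_j)\big),\qquad j=1,2,3.
\]
It is invertible and satisfies $F\one=\iota$, where $\one$ is the column vector with all entries $1$. Changing the flat coordinate permutes the columns. Put
\[
\Lambda(z)=\diag(\lambda_1,\lambda_2,\lambda_3)=\diag\Big(\tfrac{x}{\sqrt2}+\tfrac{\sqrt6\,y}{2},\ \tfrac{x}{\sqrt2}-\tfrac{\sqrt6\,y}{2},\ -\sqrt2\,x\Big).
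\]
Note that $|\dif\lambda_j|=\sqrt2$ for each $j$. Define a matrix valued $1$-form $\Xi$ by
\begin{equation}\label{eqn_frame}
\dif F=F(\dif\Lambda+\Xi).
\end{equation}

\begin{lemma}\label{lemma_xi}
Where $K\le\frac12$, we have $\|\Xi\|\le CK$ with $C$ universal. Moreover,
\[
\Xi_{12}(\pa_x)+\Xi_{21}(\pa_x)=\tfrac{2\sqrt2}{3}\big(e^{u/2}-e^{-u}\big)\ \ge\ \tfrac{\sqrt2}{3}K .
\]
\end{lemma}
\begin{proof}
Let $E=(\iota,e^{-u/2}\iota_x,e^{-u/2}\iota_y)$. Put $a=e^{u/2}$, $b=\frac1{\sqrt2}e^{-u}$ and $\alpha=\frac12(u_x\dif y-u_y\dif x)$. Equations \eqref{eqn_structure} give $\dif E=EM$, and we have $F=E\Theta$, where
\[
M=\begin{pmatrix}0&a\,\dif x&a\,\dif y\\ a\,\dif x&-b\,\dif x&b\,\dif y-\alpha\\ a\,\dif y&b\,\dif y+\alpha&b\,\dif x\end{pmatrix},\qquad
\Theta=\frac13\begin{pmatrix}1&1&1\\ \frac1{\sqrt2}&\frac1{\sqrt2}&-\sqrt2\\ \frac{\sqrt6}2&-\frac{\sqrt6}2&0\end{pmatrix}.
\]
The matrix $\sqrt3\,\Theta$ is orthogonal, and $\Theta^{-1}M\Theta=\dif\Lambda$ when $u\equiv0$. So the coefficients of $\Xi$ are constant linear combinations of $a-1$, $b-\frac1{\sqrt2}$, $u_x$ and $u_y$. These are $O(K)$ by Lemma \ref{lemma_local}(1).

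The skew-symmetric part of $M$ does not contribute to $\Xi_{12}+\Xi_{21}$. Pairing the first two columns of $\Theta$ through the symmetric part of $M(\pa_x)$ gives
\[
\Xi_{12}(\pa_x)+\Xi_{21}(\pa_x)=\tfrac23(\sqrt2\,a-2b),
\]
which is the stated value. Finally, $e^{u/2}-e^{-u}\ge1-e^{-3u/2}\ge K/2$.
\end{proof}

Let $\tri\subset\RP$ be the projectivization of the open positive octant.

\begin{lemma}\label{lemma_triangle}
Let $(q_n)$ be a sequence in $\Omega$.
\begin{enumerate}
\item If $K(q_n)\to0$, then the cones $F(q_n)^{-1}\cone$ converge to the positive octant.
\item Suppose $D_n\in\mathrm{GL}(3,\R)$ satisfies $D_n^{-1}\Omega\to\tri$ and $D_n^{-1}\iota(q_n)=\one$. Then $K(q_n)\to0$, and $D_n^{-1}F(q_n)\to\Id$ for suitable flat coordinates at the $q_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The affine sphere over $\tri$ is a multiple of $z\mapsto e^{\Lambda(z)}\one$, and its frame is the same multiple of $e^{\Lambda(z)}$. Affine spheres and their frames are equivariant under $\mathrm{GL}(3,\R)$ up to scalars. So (2) follows from the continuity in (B), the scalar being fixed by $F\one=\iota$.

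For (1), take any subsequence. By (B), a further subsequence of $(\Omega,q_n)$ converges after projective normalization. The limit has $K=0$ at its base point, so it is a triangle by (A). The frames converge, up to permutation, to a frame whose columns span the cone over this triangle.
\end{proof}

\section{Total curvature along a ray}\label{sec_wiener}

In this chapter we prove Theorem \ref{thm_wiener}. All constants are universal.

\subsection{Setup}
Both integrands are at most $1$, so we may assume $N\geq2$. If $\Omega$ is a triangle, both integrals vanish. Otherwise $K>0$, and $\rho$ is finite by Lemma \ref{lemma_local}(3). It is $1$-Lipschitz by definition. Put $J=\int_0^Ne^{-\sqrt6\rho(t)}\dif t$ and
\[
\dom=\{x+iy\mid 0<x<N,\ |y|<\rho(x)\},\quad S=\{x+iy\mid0\le x\le N,\ |y|\ge\rho(x)\}.
\]
The normal exponential map of $\gamma$ is a local isometry from $\dom$ to $\Omega\setminus Z$ sending $t$ to $\gamma(t)$. We use it to regard $K$ and $w$ as functions on $\dom$.

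Let $\mathcal G>0$ be the decaying fundamental solution of $6-\Delta$ on $\C$. It is radial, and
\begin{equation}\label{eqn_green}
\int_\R\mathcal G(x+iy)\,\dif x=\frac{e^{-\sqrt6|y|}}{2\sqrt6}.
\end{equation}
For a closed set $S'\subset\C$, put $W_{S'}=\mathcal G*1_{S'}$. This function is continuous, lies between $0$ and $\frac16$, and satisfies $\Delta W_{S'}=6W_{S'}$ outside $S'$. By \eqref{eqn_green},
\begin{equation}\label{eqn_ws}
\int_\R W_S(x)\,\dif x=J/6 .
\end{equation}
Since $\rho$ is $1$-Lipschitz, each point of $S$ is a vertex of a triangle in $S$ with area $\frac12$ and diameter $\sqrt2$. Hence there is $c_0>0$ such that
\begin{equation}\label{eqn_c0}
W_S(z)\ge c_0\quad\text{whenever }\dist(z,S)\le2 .
\end{equation}
On the vertical sides of $\dom$ we use the barrier $H=e^{-\sqrt6x}+e^{-\sqrt6(N-x)}$. It satisfies $\Delta H=6H$ and $\int_0^NH\,\dif x\le1$.

\subsection{The upper bound}
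Let $\dom^-=\{x+iy\in\dom\mid|y|<\rho(x)-2\}$. Each point of its closure is the center of a flat disk of radius $\sqrt2$, so $w\le2$ there by Lemma \ref{lemma_local}(3). By \eqref{eqn_c0},
\[
w\le\tfrac2{c_0}W_S+2H
\]
on $\pa\dom^-$. Since $\Delta w\geq6w$, this holds throughout $\dom^-$. At the points of $(0,N)$ outside $\dom^-$ we have $K\le1\le W_S/c_0$. Thus $K\le C(W_S+H)$ on all of $(0,N)$, and \eqref{eqn_ws} gives the upper bound.

\subsection{The lower bound}
The curvature need not be bounded away from $0$ on the whole upper and lower boundary of $\dom$. We show that the part of the boundary where it is so bounded carries a definite fraction of $J$.

\medskip
\textbf{Step 1. Contact points.}
As $\rho$ is $1$-Lipschitz, any two points $z,z'\in\dom$ are joined in $\dom$ by a path of length at most $4|z-z'|$: move vertically toward the real axis, then horizontally, then vertically. By Lemma \ref{lemma_local}(1), $\log K$ therefore extends to a $4C_0$-Lipschitz function on $\overline\dom$. Put
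\[
T=\{s\in[0,N]\mid K=1\text{ at }s+i\rho(s)\text{ or at }s-i\rho(s)\},
\]
and let $P$ be the set of points of $[0,N]$ within distance $1$ of $T$.

Suppose $\rho(t)<\min(t,N-t)$. The square $\{|x-t|+|y|\le\rho(t)\}$ then lies in $\overline\dom$. The maximum of $K$ on it is $1$, since otherwise Lemma \ref{lemma_local}(2) would allow us to enlarge it. As $K<1$ on $\dom$, the maximum is attained at a point $s\pm i\rho(s)$ with $s\in T$. Hence $\rho(t)\ge\rho(s)+|t-s|$. It follows that
\[
\rho(t)\ge\rho(x)+|t-x|-2\quad\text{for all }x\in[s-1,s+1]\cap[0,N].
\]
This interval lies in $P$ and has length at least $1$. Thus, for every $t\in[0,N]$,
\[
e^{-\sqrt6\rho(t)}\le H(t)+e^{2\sqrt6}\int_Pe^{-\sqrt6\rho(x)}e^{-\sqrt6|t-x|}\,\dif x ,
\]
where the term $H(t)$ covers the case $\rho(t)\geq\min(t,N-t)$. Integrating in $t$ gives
\begin{equation}\label{eqn_p}
J\le1+C\int_Pe^{-\sqrt6\rho(x)}\dif x .
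\end{equation}

\textbf{Step 2. A potential supported near the contact points.}
Let
\[
S'=\{x+iy\mid x\in P,\ \rho(x)\le|y|\le\rho(x)+1\}\subset S.
\]
By \eqref{eqn_green}, $\int_\R W_{S'}\dif x=\frac16(1-e^{-\sqrt6})\int_Pe^{-\sqrt6\rho}\dif x$. Since $S'$ lies in the strip $0\le x\le N$, the part of the integral over $\R\setminus[0,N]$ has a universal bound. With \eqref{eqn_p}, we obtain $c_1>0$ such that
\begin{equation}\label{eqn_wsp}
\int_0^NW_{S'}(x)\,\dif x\ge c_1J-C .
\end{equation}

\textbf{Step 3. Comparison.}
Put $\widehat K(z)=K(z)+K(\bar z)$, so that $\Delta\widehat K\le6\widehat K$ in $\dom$. For $R>0$ let $\varepsilon(R)=\int_{|z|\ge R}\mathcal G$, which tends to $0$ as $R\to+\infty$. We claim that on $\pa\dom$,
\begin{equation}\label{eqn_compare}
W_{S'}\le e^{4C_0(R+3)}\widehat K+\frac{\varepsilon(R)}{c_0}W_S+H .
\end{equation}
On the vertical sides this holds because $W_{S'}\le\frac16\le H$. Let $z=x\pm i\rho(x)$. If $\dist(z,S')\ge R$, then $W_{S'}(z)\le\varepsilon(R)$, and \eqref{eqn_c0} applies. Otherwise $z$ is within distance $R+3$ of a point $s\pm i\rho(s)$ with $s\in T$. Then $\widehat K(z)\ge e^{-4C_0(R+3)}$ by Step 1. This proves the claim.

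By the maximum principle, \eqref{eqn_compare} holds in $\dom$. Integrate it over $(0,N)$ and use \eqref{eqn_ws} and \eqref{eqn_wsp}:
\[
c_1J-C\le2e^{4C_0(R+3)}\int_0^NK(\gamma(t))\,\dif t+\frac{\varepsilon(R)}{6c_0}J+1 .
\]
Choosing $R$ with $\varepsilon(R)\le3c_0c_1$ gives the lower bound and completes the proof of Theorem \ref{thm_wiener}. \qed

\medskip
In particular, a ray is clear if and only if $K$ is integrable along it. By Lemma \ref{lemma_local}(1), $K$ tends to $0$ along a clear ray, and any ray parallel to a clear ray is clear.

\section{Edges and negative rays}\label{sec_edges}

\subsection{From rays to edges}
We use Levinson's theorem in the following form, obtained by transposing \cite[Theorem 1.3.1]{eastham}. Let $L$ be a constant real diagonal matrix, possibly with repeated entries, and let $\Xi(t)$ be continuous and integrable on $[0,+\infty)$. Then every invertible solution of $F'=F(L+\Xi)$ has the form
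\begin{equation}\label{eqn_levinson}
F(t)=Ae^{tL}(\Id+o(1))\quad\text{as }t\to+\infty
\end{equation}
for a constant invertible matrix $A$. By Lemma \ref{lemma_xi}, this applies to the frame along any clear ray.

\begin{proposition}\label{prop_ray}
Let $\gamma$ be a clear negative ray, and take a flat coordinate along it with $\gamma(t)=t$. There is a basis $(a_1,a_2,a_3)$ of $\R^3$ with the following properties.
\begin{enumerate}
\item The segment $I=\{[s_1a_1+s_2a_2]\mid s_1,s_2>0\}$ is an edge of $\Omega$.
\item For each $y_0>0$ and all large $x_0$, the coordinate extends to a half-band $\{x\ge x_0,\ |y|\le y_0\}$. Uniformly for $|y|\le y_0$, we have
\[
\lim_{x\to+\infty}[\iota(x+iy)]=\big[e^{\sqrt6y/2}a_1+e^{-\sqrt6y/2}a_2\big].
\]
\item The resulting map $(x_0,+\infty]\times(-y_0,y_0)\to\overline\Omega$ is a homeomorphism onto an open subset.
\end{enumerate}
\end{proposition}
\begin{proof}
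Since $K(\gamma(t))\to0$, Lemma \ref{lemma_local} gives the half-band and shows that $K\to0$ uniformly on it as $x\to+\infty$. Let $A=(a_1,a_2,a_3)$ be given by \eqref{eqn_levinson} along $\gamma$. Integrating \eqref{eqn_frame} along vertical segments gives $F(x+iy)=F(x)(e^{\Lambda(iy)}+o(1))$. Hence, uniformly for $|y|\le y_0$,
\begin{equation}\label{eqn_asymp}
F(z)=Ae^{\Lambda(z)}(\Id+o(1)).
\end{equation}
Applying this to $\one$, we get
\[
e^{-x/\sqrt2}\,\iota(x+iy)\to e^{\sqrt6y/2}a_1+e^{-\sqrt6y/2}a_2,
\]
which proves (2). As $|\iota|\to+\infty$, the limits lie in $\pa\Omega$. So $I\subset\pa\Omega$.

To see that $I$ is maximal, let $v=s_1a_1+s_2a_2\in\overline\cone$. By \eqref{eqn_asymp}, $e^{x/\sqrt2}F(x)^{-1}v$ converges to $(s_1,s_2,0)$. Lemma \ref{lemma_triangle}(1) then gives $s_1,s_2\ge0$. This proves (1).

The map in (3) is a continuous injection between surfaces with boundary. It sends interior to interior and boundary to boundary. It is therefore open, by invariance of domain applied to the doubles.
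\end{proof}

\subsection{The frame near an edge}
Let $I$ be an edge. Choose linear coordinates $(X_1,X_2,X_3)$ such that $X_3>0$ on $\cone$ and
\[
\overline\cone\cap\{X_3=0\}=\{(X_1,X_2,0)\mid X_1,X_2\geq0\}
\]
is the closed cone over $I$. Given $M>1$ and $\varepsilon>0$, put
\[
U_1=\{[X]\in\tri\mid M^{-1}<X_2/X_1<M,\ X_3/X_1<\varepsilon\}.
\]
If the endpoint $[1:0:0]$ of $I$ is a corner, we can also arrange that the other tangent line there is $\{X_2=0\}$, with $X_2>0$ on $\cone$. In that case put
\[
U_2=\{[X]\in\tri\mid X_2/X_1<M,\ X_3/X_2<M,\ X_3/X_1<\varepsilon\}.
\]
Write $\iota=(\iota_1,\iota_2,\iota_3)$, and define
\[
D=\diag(\iota_1,\iota_2,\iota_3),\qquad G=D^{-1}F .
\]
Then $G\one=\one$. The next lemma is a version of \cite[Lemma 7.1]{nie} that also controls the frame.

\begin{lemma}\label{lemma_near}
Let $U$ be $U_1$ or $U_2$. Given $M>1$ and a small $\eta>0$, the following holds for all small $\varepsilon$. We have $U\subset\Omega$ and $K\le\eta$ on $U$, and there is a locally flat coordinate function $z:U\to\C$ for which every entry of $G-\Id$ is at most $\eta$ in absolute value.
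\end{lemma}
\begin{proof}
For fixed $M$ and small $\varepsilon$, the inclusion $U\subset\Omega$ follows from convexity. In the case of $U_2$, one uses that $\Omega$ contains points with $X_1>0$ and $X_3/X_2$ arbitrarily large, since $\{X_2=0\}$ is a tangent line.

Let $q_n\in U$ be a sequence with $X_3/X_1\to0$, and put $D_n=D(q_n)$. We claim that $D_n^{-1}\Omega\to\tri$. If $Y$ lies in the open octant, then $[D_nY]$ lies in a set of the same type as $U$, with a larger fixed $M$ and with $\varepsilon\to0$. So $[Y]\in D_n^{-1}\Omega$ for large $n$.

Conversely, let $Y$ be a limit of unit vectors of $D_n^{-1}\overline\cone$. Clearly $Y_3\geq0$. For each $\delta>0$, compactness gives $M_\delta$ such that $X_1+\delta X_2+M_\delta X_3\geq0$ on $\overline\cone$. Hence on $D_n^{-1}\overline\cone$ we have
\[
Y_1+\delta\frac{\iota_2}{\iota_1}(q_n)Y_2+M_\delta\frac{\iota_3}{\iota_1}(q_n)Y_3\ge0 .
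\]
Letting $n\to\infty$ and then $\delta\to0$ gives $Y_1\geq0$. For $U_1$, the symmetric argument gives $Y_2\ge0$. For $U_2$, this holds because $X_2>0$ on $\cone$. The claim follows.

By Lemma \ref{lemma_triangle}(2), when $\varepsilon$ is small the required bounds hold at each point of $U$ for some flat coordinate. The other flat coordinates permute the columns of $G$, so this one is unique up to translation. Since $U$ is simply connected, these local coordinates fit together.
\end{proof}

\subsection{From edges to rays}
\begin{proposition}\label{prop_edge}
Every edge contains the limit of a clear negative ray.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lemma_near} to $U=U_1$ with $M=e$, and with $\eta$ smaller than a universal constant determined below. Let $\gamma:[0,t_{\max})\to U$ be the maximal integral curve of $\pa_x$ starting at a point where $\iota_1=\iota_2$. It is a negative geodesic. Primes denote derivatives along $\gamma$. We write $\Xi$ for $\Xi(\pa_x)$, and
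\[
L=\diag(L_1,L_2,L_3)=\tfrac1{\sqrt2}\diag(1,1,-2),\qquad m=|G_{13}|+|G_{23}|.
\]
All implied constants are universal.

\medskip
\textbf{Step 1. Differential inequalities.}
Put $\mu_i=(\log\iota_i)'$. From \eqref{eqn_frame}, $F\one=\iota$ and $G\one=\one$, we get
\begin{equation}\label{eqn_mu}
\mu_i=\big(G(L+\Xi)\one\big)_i=\tfrac1{\sqrt2}(1-3G_{i3})+O(K)
\end{equation}
and
\[
G_{ij}'=(L_j-\mu_i)G_{ij}+(G\Xi)_{ij}.
\]
For $i\in\{1,2\}$ we have $L_3-\mu_i=-\frac3{\sqrt2}+O(\eta)\le-2$. Hence, almost everywhere,
\begin{equation}\label{eqn_m}
m'\le-2m+CK .
\end{equation}
For $(i,j)=(1,2)$ or $(2,1)$, we have $L_j-\mu_i=O(m+K)$, $|G_{ij}|\le\eta$ and $(G\Xi)_{ij}=\Xi_{ij}+O(\eta K)$. Lemma \ref{lemma_xi} therefore gives
\begin{equation}\label{eqn_lyap}
(G_{12}+G_{21})'\ge\tfrac{\sqrt2}3K-C\eta(m+K).
\end{equation}

\textbf{Step 2. Integrability.}
Both $m$ and $|G_{12}+G_{21}|$ are at most $2\eta$. Integrating \eqref{eqn_m} and \eqref{eqn_lyap} over $[0,t]$, for $t<t_{\max}$, we get
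\[
\int_0^tm\le\eta+C\int_0^tK,\qquad \tfrac{\sqrt2}3\int_0^tK\le4\eta+C\eta\int_0^t(m+K).
\]
For small $\eta$, it follows that
\begin{equation}\label{eqn_int}
\int_0^{t_{\max}}(m+K)\le C\eta .
\end{equation}

\textbf{Step 3. The curve stays in $U$.}
By \eqref{eqn_mu}, $\mu_1-\mu_2=O(m+K)$. So \eqref{eqn_int} shows that the total variation of $\log(\iota_1/\iota_2)$ along $\gamma$ is at most $\frac12$ when $\eta$ is small. Also $\mu_3-\mu_1=-\frac3{\sqrt2}+O(\eta)$ lies in $[-3,-2]$. If $t_{\max}$ were finite, $\gamma$ would stay in a compact subset of $U$, which is impossible. Thus $\gamma$ is a ray, and it is clear by \eqref{eqn_int}. Along it, $\iota_1/\iota_2$ has a positive limit and $\iota_3/\iota_1\to0$. So $\gamma$ converges to a point of $I$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_edges}}
The equivalence of (b) and (c) is given by Theorem \ref{thm_wiener}. By Proposition \ref{prop_ray}, a clear negative ray converges to a point of an edge, so (c) implies (a). The same proposition shows that every point of that edge is the limit of a parallel ray, which is again clear. With Proposition \ref{prop_edge}, every point of every edge is thus the limit of a clear negative ray.

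Now let $\gamma$ be any ray with a limit point $p$ in an edge, and let $\beta$ be a clear negative ray converging to $p$. We show that $\gamma$ is coterminal to $\beta$. This proves that (a) implies (c), and completes the proof of (1).

Take a half-band $B$ around $\beta$ as in Proposition \ref{prop_ray}, with $\gamma(0)\notin B$. By part (3) of that proposition, there are points $\gamma(t_n)=x_n+iy_n\in B$ with $x_n\to+\infty$ and $y_n\to0$. Since $\ph(\dot\gamma)$ is constant, $\dot\gamma(t_n)$ takes at most three values in the coordinate of $B$. We may assume that it is independent of $n$.
\begin{itemize}
\item If this direction is not horizontal, then $\gamma$ crosses $\beta$ near $x_n$ for all large $n$. But two geodesics cannot cross twice.
\item If it is $-\pa_x$, then following $\gamma$ backward from $t_n$ shows that $\gamma(0)\in B$, a contradiction.
\end{itemize}
So the direction is $\pa_x$, and $\gamma$ is coterminal to a horizontal ray of $B$. It converges, necessarily to $p$. By Proposition \ref{prop_ray}(2), that horizontal ray is $y=0$, as required.

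Part (2) follows from (1) and Proposition \ref{prop_ray}(2), since the points of $I$ with parameters $y$ and $y'$ are at Hilbert distance $\sqrt6|y-y'|$. By Proposition \ref{prop_ray}(3), the sets $B\cup\pa_\infty B$ have open images in $\overline\Omega$, and these images contain a neighborhood basis of each point of an edge. This proves (3). \qed

\subsection{Rays that are not clear}
\begin{proposition}\label{prop_conv}
Every ray with $\rho(t)\to+\infty$ converges to a point of $\pa\Omega$. The limit is an extreme point unless the ray is negative and clear.
\end{proposition}
\begin{proof}
For a triangle, convergence follows from the formula $\iota=e^\Lambda\one$, so assume $K>0$. By Lemma \ref{lemma_local}(3), $K\to0$ along the ray. Its limit set is therefore a compact connected subset of $\pa\Omega$.

For a linear form $\ell$, the row vector $\xi=\ell F$ satisfies $\xi'=\xi(L+o(1))$ along the ray, where $L=\dif\Lambda(\dot\gamma)$ is diagonal, traceless and nonzero. Let $\mu<0$ be its smallest entry. Write $\xi=(\xi_-,\xi_+)$, where $\xi_-$ consists of the components belonging to $\mu$. For large $t$, the cone $|\xi_+|\le|\xi_-|$ is preserved by the backward flow. By compactness, some nonzero solution stays in this cone for all large $t$. It satisfies $(\log|\xi_-|)'=\mu+o(1)$, so it tends to $0$.

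For the corresponding $\ell\neq0$ we get $\ell(\iota(\gamma(t)))\to0$. Hence the limit set lies on a line. If it had more than one point, it would meet an edge, and Theorem \ref{thm_edges} would force the ray to converge. So it is a single point. The last assertion also follows from Theorem \ref{thm_edges}.
\end{proof}

\section{Corners and positive rays}\label{sec_corners}

\subsection{Proof of Theorem \ref{thm_corners}(1)}
The edges of $\Omega^*$ correspond bijectively to the corners of $\Omega$. The edge associated with a corner $p$ consists of the supporting lines at $p$ other than the two tangent lines. Each of these lines meets $\overline\Omega$ only at $p$.

By (C), the clear positive rays of $\Omega$ are the clear negative rays of $\Omega^*$. Theorem \ref{thm_edges} thus gives a bijection between their parallel classes and the corners. Along such a ray, $[\iota^*]$ converges to a line $\ell$ in the edge associated with a corner $p$, and $|\iota^*|\to+\infty$. Since $\iota^*(\iota)=1$ and $|\iota|$ is bounded below, every limit point of the ray in $\overline\Omega$ lies on $\ell$. So the ray converges to $p$. \qed

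\subsection{Proof of Theorem \ref{thm_corners}(2)}
Put $\nu=e^{\pi i/3}$ and $V=\{0\le\arg z\le\pi/3\}$. Let $\beta$ be a clear positive ray converging to $p$, with a flat coordinate in which $\beta(t)=t\nu$. By \eqref{eqn_levinson},
\begin{equation}\label{eqn_positive}
F(t\nu)=A'\diag\big(e^{\sqrt2t},e^{-t/\sqrt2},e^{-t/\sqrt2}\big)(\Id+o(1)).
\end{equation}
Hence $e^{-\sqrt2t}\iota(t\nu)$ converges to the first column $a_1'$ of $A'$, and $p=[a_1']$.

\medskip
\textbf{The ``if'' part.} Identify the sector with $V$ by a flat coordinate. Then $K\to0$ uniformly at infinity in $V$. This follows from Lemma \ref{lemma_local}(1) at points within a bounded distance of the sides, and from Lemma \ref{lemma_local}(3) at points far from them.

Let $A$ be the matrix in \eqref{eqn_asymp} for the negative side, and let $\ell$ be the third row of $A^{-1}$. Then $\ker\ell$ is the line containing $I$. The row vector $\xi=\ell F$ satisfies $|\xi(t)|=e^{-\sqrt2t}(1+o(1))$ for real $t\to+\infty$. By \eqref{eqn_frame}, $|\dif\log|\xi||\le\sqrt2+o(1)$ at infinity in $V$. The segment from $t$ to $t\nu$ has length $t$, so $|\xi(t\nu)|\le e^{o(t)}$. Therefore
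\[
\ell(a_1')=\lim_{t\to+\infty}e^{-\sqrt2t}\xi(t\nu)\one=0 .
\]
Thus $p\in\overline I$. Being a corner, $p$ is an endpoint of $I$.

\medskip
\textbf{The ``only if'' part.} Use the coordinates of Lemma \ref{lemma_near} for $U_2$, with $p=[1:0:0]$. Let $\gamma$ be a clear negative ray converging to a point of $I$, and let $\beta$ be as above. Define a diffeomorphism $\psi:\tri\to\C$ by $[e^{\Lambda(\psi(q))}\one]=q$.

By \eqref{eqn_asymp}, along $\gamma$ the functions $\iota_1,\iota_2,\iota_3$ are asymptotic to positive multiples of $e^{t/\sqrt2},e^{t/\sqrt2},e^{-\sqrt2t}$. Along $\beta$, they are asymptotic to positive multiples of $e^{\sqrt2t},e^{-t/\sqrt2},e^{-t/\sqrt2}$. For $\iota_1$ this has been shown above. For $j=2,3$, the form $X_j$ vanishes at $a_1'$, so \eqref{eqn_positive} shows that $e^{t/\sqrt2}X_jF$ converges to a nonzero row $(0,s,s')$. As $X_j\geq0$ on $\cone$, Lemma \ref{lemma_triangle}(1) gives $s,s'\geq0$. Hence $e^{t/\sqrt2}\iota_j\to s+s'>0$. We conclude that
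\[
\psi(\gamma(t))=t+O(1),\qquad\psi(\beta(t))=t\nu+O(1).
\]
In particular, if $M$ is large, both rays eventually stay in $U_2$, whatever the value of $\varepsilon$.

Fix such an $M$ and apply Lemma \ref{lemma_near} with $\eta$ small. For the resulting coordinate $z$ on $U_2$ we have
\[
\dif\log\iota_j=\big(G(\dif\Lambda+\Xi)\one\big)_j=\dif\lambda_j+O(\eta).
\]
So $\dif\psi=\dif z+O(\eta)$. The set $\psi(U_2)$ is convex, being cut out by three linear inequalities. Hence $\Phi=z\circ\psi^{-1}$ differs from the identity by a $\frac1{10}$-Lipschitz map, and is a bi-Lipschitz embedding. In the coordinate $z$, the tails of $\gamma$ and $\beta$ are half-lines with directions close to $1$ and $\nu$. These directions are negative and positive respectively, so they are exactly $1$ and $\nu$.

Join disjoint tails of $\gamma$ and $\beta$ by an arc in $U_2$, forming a properly embedded line $c$. The complement of $\psi(U_2)$ is connected, so one of the two closed sides of $\psi(c)$ lies in $\psi(U_2)$. The map $\Phi$ embeds this side properly, hence onto a closed side of $z(c)$. Outside a compact set, $\psi(U_2)$ lies in an arbitrarily small enlargement of the sector $V$, so the image lies in a sector of angle less than $\pi$. It is therefore the side of $z(c)$ lying between the two half-lines, and it contains a translate of $V$.

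This translate is a sector in $\Omega\setminus Z$ whose sides are parallel to $\gamma$ and $\beta$. They are clear, and they converge to a point of $I$ and to $p$, by Theorem \ref{thm_edges}(2) and part (1). \qed

\section{Poles and examples}\label{sec_ex}

\subsection{Poles}
\begin{proof}[Proof of Corollary \ref{coro_pole}]
A neighborhood of a third order pole is the quotient of a flat half-plane by a translation along its boundary \cite[\S5.5]{nie}. Each component $\Pi$ of its preimage in $\Omega$ is such a half-plane. Since $\gamma$ tends to the pole, its lifts to $\Pi$ make an angle $\theta\in(0,\pi)$ with $\pa\Pi$. Thus $\rho(t)\geq t\sin\theta-O(1)$, and these lifts are clear. By Theorem \ref{thm_edges}, the limits of the rays parallel to them fill an edge $I_\Pi$.

Such rays in different components $\Pi$ are not parallel, because their distances to $\pa\Pi$ tend to infinity. So the edges $I_\Pi$ are distinct. The universal cover of $\Sigma'_\gamma$ is the open subset of $\Omega'$ obtained by adding all these rays to $\Omega$. Theorem \ref{thm_edges}(3) identifies it equivariantly with the convex set $\Omega\cup\bigcup_\Pi I_\Pi$. This is the required extension, and the statement about metrics is Theorem \ref{thm_edges}(2).
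\end{proof}

\begin{remark}
Around a pole of order $n+3\geq4$, the half-plane model of \cite[\S5.2]{nie} gives $n$ parallel classes of negative rays alternating with $n$ classes of positive rays. All of them are clear, and consecutive classes bound sectors of angle $\pi/3$. Theorems \ref{thm_edges} and \ref{thm_corners} thus recover the $n$ sides and $n$ vertices found in \cite{dw,nie}, together with the metrics on the sides.
\end{remark}

\subsection{Beyond poles}
\begin{example}[\textbf{An essential singularity}]
Let $\Sigma=\C$ and $\ph=-e^{3\zeta}\dif\zeta^3$. The map $z=e^\zeta$ identifies the flat surface with the universal cover of $\C\setminus\{0\}$. Every ray has linearly growing clearance, and its parallel class is determined by the limit $\theta\in\R$ of $\operatorname{Im}\zeta$. The ray is negative for $\theta\in\frac{2\pi}3\mathbb Z$ and positive for $\theta\in\frac\pi3+\frac{2\pi}3\mathbb Z$. So the edges and corners of $\Omega$ form a single bi-infinite polygonal chain.
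\end{example}

\begin{example}[\textbf{The threshold}]\label{ex_log}
For $c>0$, let $\Sigma=\{x+iy\mid x>1,\ |y|<c\log x\}$ and $\ph=-\dif z^3$. All rays are horizontal, negative and parallel, with $\rho(t)=c\log t+O(1)$. Hence $\pa\Omega$ is always of class $C^1$. The domain $\Omega$ is strictly convex if $c\le1/\sqrt6$, and has exactly one edge if $c>1/\sqrt6$.
\end{example}

\begin{example}[\textbf{Squares cannot be replaced by disks}]\label{ex_slits}
For $n\geq3$, define $d_n$ by $\sqrt6\,d_n=\log n+\frac54\log\log n$. Let $\Sigma$ be $\C$ with the slits $\{n^2+iy\mid y\geq d_n\}$ removed, and let $\ph=-\dif z^3$. Along the positive real axis, $\rho(t)=\min_n(d_n+|t-n^2|)$. Since $\sum e^{-\sqrt6d_n}<+\infty$, this ray is clear and converges to a point of an edge.

Let $r(t)$ be the radius of the largest flat disk centered at $t$. Then $r(t)\le d_n+\frac12$ for $|t-n^2|\le\sqrt{d_n}$. Since $\sum\sqrt{d_n}\,e^{-\sqrt6d_n}=+\infty$, the integral $\int_0^{+\infty}e^{-\sqrt6r(t)}\dif t$ diverges.
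\end{example}

\end{document}
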